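\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=32mm,right=32mm,top=32mm,bottom=36mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Wh}{\mathsf{w}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
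\newcommand{\weaksto}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}

\title[Invariants of weak transport]{Invariants of the weak transport of currents\\ and Taylor's relaxation hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geometric transport equation describes $k$-currents carried by a vector field in $d$ dimensions. For $k=1$ and $d=3$ it is the induction equation of ideal magnetohydrodynamics (MHD). A Lipschitz driving field preserves the whole topology of the current. We determine what is preserved when the driving field and the density of the current are merely bounded. Two boundaryless currents on the torus are joined by such a solution if and only if they are homologous and, when $d-k$ is an even divisor of $d+1$, a single helicity integral vanishes. We also compute the weak* closure of the set of solutions. Both results extend to the full ideal MHD system, whose bounded weak solutions therefore have no invariant other than the mean velocity, the mean magnetic field and the magnetic helicity. This establishes, for bounded weak solutions, the hypothesis behind Taylor's theory of plasma relaxation. In particular, every bounded initial datum launches a global bounded weak solution which reaches Woltjer's energy minimiser in finite time. The main tool is an extension theorem for closed forms, proved by obstruction theory on a Whitney decomposition. Finally, we show by means of Hofer's metric that, in the presence of a guide field, further invariants survive as soon as the driving field is continuous.
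\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Magnetic field lines in a perfect conductor, vortex lines in an ideal fluid and dislocations in a crystal are all carried along by a velocity field. Bonicatto, Del Nin and Rindler~\cite{BDR} placed these processes in a common framework, the \emph{geometric transport equation}
\begin{equation}\label{eq:GTE}\tag{GTE}
\frac{\dd}{\dd t}T_t+\Lcal_{b_t}T_t=0,\qquad \Lcal_{b_t}T_t=-\partial(b_t\wedge T_t),
\end{equation}
for a path of boundaryless $k$-currents $T_t$ in $d$ dimensions and a driving field $b_t$. If $k=1$, $d=3$, and $T_t$ is given by a divergence-free vector field $B_t$, this is the induction equation $\partial_tB+\curl(B\times b)=0$. Coupling it to the momentum balance for the fluid velocity $u=b$ gives the system of \emph{ideal magnetohydrodynamics},
\begin{equation}\label{eq:MHD}\tag{MHD}
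\left\{\begin{aligned}
&\partial_tu+\dive(u\otimes u-B\otimes B)+\nabla q=0, &&\dive u=0,\\
&\partial_tB+\curl(B\times u)=0, &&\dive B=0.
\end{aligned}\right.
\end{equation}

If $b$ is smooth~\cite{BDR} or Lipschitz~\cite{BDR2,BD}, the only normal solution of~\eqref{eq:GTE} is the pushforward of $T_0$ under the flow. All knots and links are then frozen in. The equation, however, makes sense for fields which have no flow, and one of the aims of~\cite{BDR} is to understand how far its weak solutions still describe the motion of physical objects. In this work we answer the following form of that question: \emph{which states can a weak solution reach from a given one?} Equivalently, we list everything that weak solutions conserve. We work on the torus $\T^d=\R^d/\Z^d$, with bounded driving fields and currents of bounded density.

\subsection*{Helicity and Taylor's hypothesis}

For magnetic fields this question has a long history. The \emph{helicity} of a divergence-free field $B$ with zero mean on $\T^3$ is
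\[
\Hcal(B):=\int_{\T^3}A\cdot B\,\dd x,\qquad \curl A=B .
\]
Woltjer~\cite{Wol} showed that it is conserved, and that the fields of least energy with given helicity are eigenfields of the curl. A smooth evolution cannot in general reach these fields, since it has infinitely many other invariants. For instance, a field modelled on the Borromean rings can have zero helicity, and yet its energy stays bounded from below under all smooth incompressible motions~\cite{Fre,FH}; see~\cite{AK} for an overview. In 1974 Taylor~\cite{Tay} based his theory of plasma relaxation on the hypothesis that turbulence preserves the total helicity and destroys all the other topological invariants.

The first half of this hypothesis is well understood. Helicity is conserved by weak solutions in $L^3$~\cite{CKS,KL} and by ideal limits of Leray--Hopf solutions~\cite{FL}, while it can fail to be conserved by weak solutions below $L^3$~\cite{BBV,FLS2}. Less is known about the second half. Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT} proved that every \emph{regular integral} invariant of volume-preserving diffeomorphisms is a function of the helicity. This restricts the form of an invariant, but does not connect any two fields. Faraco, Lindberg and Sz\'ekelyhidi~\cite{FLS1,FLS2} proposed to study Taylor's theory through bounded weak solutions of~\eqref{eq:MHD}, and constructed such solutions which dissipate energy and have prescribed helicity. They introduced a relaxed system, in which the electric field $E=B\times u$ is only required to satisfy $E\cdot B=0$, and showed how to pass from its \emph{piecewise constant} solutions to exact ones. Dynamo problems are studied in the setting of~\eqref{eq:GTE} in~\cite{DFLM}. To our knowledge, it has remained open whether bounded weak solutions have invariants beyond the known ones, and whether the relaxed system describes their weak limits exactly.

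\subsection*{Main results}

We identify a boundaryless $k$-current of bounded density with a closed bounded form of degree $m=d-k$. We call the dimensions \emph{critical} if $m$ is even and divides $d+1$. The first critical case is that of lines in three-space. We prove the following:

\begin{itemize}
\item \emph{Extension Theorem~\ref{thm:ext}:} A closed bounded form on a space-time cube can be replaced, keeping its boundary values, by a solution of~\eqref{eq:GTE} with finitely many values. The only obstruction is one integral in the critical case.
\item \emph{Reachability Theorem~\ref{thm:reach}:} For all $0\le k<d$, two currents are joined by a bounded solution of~\eqref{eq:GTE} if and only if they are homologous and, in the critical case, their relative helicity vanishes.
\item \emph{Relaxation Theorem~\ref{thm:relax}:} The weak* limits of bounded solutions of~\eqref{eq:GTE} are exactly the bounded solutions of $\frac{\dd}{\dd t}T_t=\partial R_t$, subject to one pointwise constraint in the critical case.
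\item \emph{Relaxation and Reachability Theorems~\ref{thm:MHDrelax},~\ref{thm:MHDreach} for MHD:} The relation $E\cdot B=0$ is the only nonlinear constraint which survives weak* limits of bounded solutions of~\eqref{eq:MHD}. Two bounded states with zero means are joined by a bounded weak solution if and only if they have the same helicity. Hence every bounded state can relax to a Woltjer state in finite time (Corollary~\ref{cor:taylor}).
\item \emph{Rigidity Theorem~\ref{thm:rigid}:} If the driving field is continuous and one component of $B$ stays positive, then the Hofer norm of the return map of the field lines is conserved. This fails for bounded driving fields (Example~\ref{ex:reconnect}).
\end{itemize}

The solutions of~\eqref{eq:MHD} obtained here are weakly* continuous in time, and we do not claim that their energy is monotone or that they are limits of resistive solutions. For general data an energy inequality is in fact impossible: by weak--strong uniqueness it would prevent a smooth steady state from moving at all.

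\subsection*{Technical aspects}

Let us explain the case $k=1$, $d=3$. The pair $(B,E)$ is a closed $2$-form $F$ in space-time, and $E\cdot B=0$ means $F\wedge F=0$. This constraint is destroyed by mollification and interpolation. It is also preserved by weak limits, so an error in it cannot be removed by adding fast oscillations.

It holds automatically, however, if $F$ is the pullback of an area form under a map into $S^2$. We therefore quantise the flux. On a Whitney cube of side $\ell$ we round it to multiples of $\ell^2$ and represent it by a map into $S^2$, and we pass from one scale to the next by a self-map of $S^2$ of degree four. The obstruction to extending these maps is a cochain of Hopf invariants. The central point is that, if the total helicity balances, this cochain has a primitive of size $\ell^4$. It can then be removed by inserting boundedly many Hopf maps per cube. Up to scaling, only finitely many local pictures occur, which gives the $L^\infty$ bound.

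Rounding bounded cochains and choosing maps from finite lists is a method of quantitative topology~\cite{CDMW,Man}. Homotopies built scale by scale from self-maps appear in~\cite{Ber,BM}, and self-similar extensions over Whitney decompositions in~\cite{WY}. The passage from~\eqref{eq:GTE} to~\eqref{eq:MHD} is a convex integration argument in the tradition of~\cite{MS,DS,FLS1,FLS2}, for which we give a short direct proof.

\section{Notation and preliminaries}

Throughout, $1\le m\le d$, $k:=d-m$, $N:=d+1$, and $X:=(0,1)\times\T^d$. In the \textbf{critical case}, where $m$ is even and divides $N$, we set $p:=N/m\ge2$. Powers of forms are wedge powers, $i_v$ is the contraction with $v$, and $e_0$ is the unit vector in the time direction. Up to Section~\ref{sc:gte}, the letter $C$ denotes constants depending only on $d$.

\subsection{Bounded solutions}\label{ss:sol}

An $m$-form $F=\beta_t+dt\wedge\epsilon_t\in L^\infty(X)$ is closed, in the sense of distributions, if and only if $d\beta_t=0$ and $\partial_t\beta_t=d\epsilon_t$ on $\T^d$. In this case $t\mapsto\beta_t$ has a weakly* continuous representative on $[0,1]$. We call $\beta_0$, $\beta_1$ the \textbf{end states} of $F$ and say that $F$ \textbf{joins} them.

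For the currents $\langle T_t,\eta\rangle:=\int\beta_t\wedge\eta$, equation~\eqref{eq:GTE} reads $\partial_t\beta_t+d(i_{b_t}\beta_t)=0$. This says that $F=\beta_t-dt\wedge i_{b_t}\beta_t$ is closed. Accordingly, a \textbf{bounded solution} of~\eqref{eq:GTE} is a closed $m$-form $F\in L^\infty(X)$ such that
\begin{equation}\label{eq:kernel}
i_{(1,b)}F=0\quad\text{a.e., for some } b\in L^\infty(X;\R^d).
\end{equation}
For $d=3$ and $m=2$ we write $F=i_B(dx_1\wedge dx_2\wedge dx_3)-dt\wedge(E\cdot dx)$. Then $dF=0$ means $\dive B=0$ and $\partial_tB+\curl E=0$, the form $F$ is simple if and only if $E\cdot B=0$, and~\eqref{eq:kernel} means $E=B\times b$.

Suppose that $G\in L^\infty(\R^N)$ is a closed $m$-form which vanishes outside a cube $Q\subset(0,1)^N$. Testing with affine forms shows that $G$ has zero mean on $Q$. Its periodisation is closed in $\R\times\T^d$, so adding it to a closed form on $X$ does not change the end states. The same remarks apply to divergence-free matrix fields.

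A \textbf{step form} is a form which is locally constant on an open set of full measure.

\subsection{Piecewise smooth forms and cochains}

All triangulations are rectilinear and locally finite, and the vertices of each simplex are ordered compatibly with its faces. We abbreviate ``piecewise linear'' to PL. A form on a polyhedron is \textbf{piecewise smooth} if it is smooth on each closed simplex of some triangulation and the pullbacks to common faces agree. Such forms pull back under PL maps, satisfy Stokes' theorem on polyhedral chains, and compute real cohomology; see~\cite{Dup,GM}.

A piecewise smooth form $\Phi$ defines the simplicial cochain $I\Phi(\tau):=\int_\tau\Phi$, and $\delta I\Phi=I\,d\Phi$, where $\delta c(\tau):=c(\partial\tau)$. The cup product of cochains satisfies $\delta(c\cup c')=\delta c\cup c'+(-1)^{\deg c}c\cup\delta c'$, and powers of cochains are cup powers. We write $\Phi_1\times\dots\times\Phi_s$ for the wedge product of the pullbacks of $\Phi_1,\dots,\Phi_s$ to the $s$-fold product space. The following standard lemma compares wedge and cup products.

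\begin{lemma}\label{lem:product}
Let $2\le s\le N$. To each ordered $i$-simplex $\tau\subset\R^N$ one can assign a polyhedral $(i+1)$-chain $P\tau$ in $\tau^s$, of mass at most $C(\diam\tau)^{i+1}$, such that the following holds. If $Z$ is a simplicial $d$-cycle, $A,\Phi_2,\dots,\Phi_s$ are piecewise smooth forms on its support with degrees adding up to $d$, and the $\Phi_l$ are closed, then
\[
\int_ZA\wedge\Phi_2\wedge\dots\wedge\Phi_s=(IA\cup I\Phi_2\cup\dots\cup I\Phi_s)(Z)+\int_{PZ}dA\times\Phi_2\times\dots\times\Phi_s .
\]
\end{lemma}

\begin{proof}
For $\tau=[v_0\dots v_i]$ let $\Delta\tau$ be the diagonal in $\tau^s$, and let
\[
\Delta'\tau:=\sum_{0\le i_1\le\dots\le i_{s-1}\le i}[v_0\dots v_{i_1}]\times[v_{i_1}\dots v_{i_2}]\times\dots\times[v_{i_{s-1}}\dots v_i]
\]
be the Alexander--Whitney diagonal. Both are chain maps, and they agree on vertices. Define $P\tau$ inductively as the cone from $(v_0,\dots,v_0)$ over the cycle $\Delta\tau-\Delta'\tau-P\partial\tau$. Then $P\tau$ is an affine image of a fixed chain, which gives the mass bound. Moreover, $\partial PZ=\Delta Z-\Delta'Z$. Apply Stokes' theorem to $A\times\Phi_2\times\dots\times\Phi_s$ on $PZ$.
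\end{proof}

In the critical case we shall use this with $Z=\partial\sigma$ for an $N$-simplex $\sigma$. If $\Phi=dA$ is an $m$-form on $\partial\sigma$, then $\delta(IA\cup(I\Phi)^{p-1})=(I\Phi)^p$, and so
\begin{equation}\label{eq:CS}
\int_{\partial\sigma}A\wedge\Phi^{p-1}=(I\Phi)^p(\sigma)+\delta h_\Phi(\sigma),\qquad h_\Phi(\tau):=\int_{P\tau}\Phi\times\dots\times\Phi .
\end{equation}

\subsection{Obstruction theory}\label{ss:obs}

We recall the following classical facts~\cite{GM}. Let $Y$ be a simply connected compact polyhedron or a circle, and let $f$ map the $i$-skeleton of a simplicial complex into $Y$. The homotopy classes $[f|_{\partial\sigma}]\in\pi_i(Y)$, where $\sigma$ runs over the $(i+1)$-simplices, form a cocycle, the \textbf{obstruction cocycle}. It vanishes if and only if $f$ extends to the $(i+1)$-skeleton. Given a cochain $\kappa$ with values in $\pi_i(Y)$, one can change $f$ in the interior of each $i$-simplex $\tau$ by inserting a sphere of class $\kappa(\tau)$. This adds $\delta\kappa$ to the obstruction cocycle. Composition with a map $D\colon Y\to Y$ acts on all these classes by $D_*$. By relative simplicial approximation~\cite{Zee}, extensions and modifications of PL maps can be taken PL.

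\section{The extension theorem}

All our existence results rest on the following solution of a Dirichlet problem.

\begin{theorem}[Extension]\label{thm:ext}
There is a finite set $\Fcal=\Fcal(d,m)$ of $m$-covectors on $\R^N$, each annihilated by a vector of the form $(1,b)$, with the following property. Let $Q\subset\R^N$ be an open coordinate cube and let $\bar F$ be a closed $m$-form on $Q$ with $\|\bar F\|_\infty\le1$. In the critical case assume that
\begin{equation}\label{eq:compat}
\int_Q\bar F^p=0 .
\end{equation}
Then there is a step form $F\colon Q\to\Fcal$ such that $(F-\bar F)\one_Q$ is closed in $\R^N$.
\end{theorem}

The proof occupies this section. After a translation and a dilation, $Q=(-1,1)^N$.

\subsection{A self-similar target}

For $d=3$ and $m=2$, the space $Y$ below is $S^2$ and $\Wh$ is the Hopf invariant in Whitehead's integral form~\cite{Whi}.

\begin{lemma}\label{lem:target}
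There are a connected compact polyhedron $Y$ with $\dim Y\le d$, a closed piecewise smooth $m$-form $\omega$ on $Y$ which is constant on the simplices of a triangulation, and a PL map $D\colon Y\to Y$ fixing a base point, such that $D^*\omega=2^m\omega$ and:
\begin{enumerate}
\item[(i)] $Y$ is simply connected or a circle, and integration of $\omega$ is an isomorphism $\pi_m(Y)\to\Z$.
\item[(ii)] $\pi_i(Y)$ is finite for $m<i\le d$, except for $i=d$ in the critical case.
\item[(iii)] In the critical case, $\Wh[f]:=\int_{S^d}A\wedge(f^*\omega)^{p-1}$, where $dA=f^*\omega$, defines a homomorphism $\Wh\colon\pi_d(Y)\to\R$ with finite kernel and infinite cyclic image. Moreover, $\Wh\circ D_*=2^N\Wh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the group generated by the reflections of $\R^m$ in the hyperplanes $\{y_i=l\}$, $l\in\Z$. Let $\Sph$ be the quotient of $\R^m$ by its orientation-preserving subgroup. This is the double of the unit cube, hence a PL $m$-sphere. The form $\omega=\frac12dy_1\wedge\dots\wedge dy_m$ and the map $D(y)=2y$ descend to $\Sph$, with $\int_\Sph\omega=1$ and $D^*\omega=2^m\omega$. The base point is $0$. If $m$ is odd we take $Y:=\Sph$, and (ii) is Serre's finiteness theorem.

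If $m$ is even, put $j:=\lfloor d/m\rfloor$ and let $Y:=J_j(\Sph)$ be the James reduced product. It is obtained from $\Sph^j$ by identifying tuples which agree once their entries equal to $0$ are deleted. If we triangulate $\Sph$ with $0$ as a vertex, these identifications are affine maps between products of simplices, so $Y$ is a compact polyhedron. We let $D$ act on each entry, and we let $\omega$ be the sum of the pullbacks of the above form from the $j$ factors. Both respect the identifications.

The space $Y$ has one cell in each of the dimensions $0,m,\dots,jm$, which gives (i). Its rational cohomology ring is $\mathbb{Q}[x]/(x^{j+1})$ with $\deg x=m$, see~\cite[Section~3.2]{Hat}. Its minimal model therefore has two generators $x,y$, with $dy=x^{j+1}$. Hence the finitely generated groups $\pi_i(Y)$ have rank one for $i=m$ and $i=(j+1)m-1$, and are finite otherwise~\cite{GM}. We have $(j+1)m-1\ge d$, with equality exactly in the critical case. This proves (ii).

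In the critical case $p=j+1$, so $\omega^p=0$ for reasons of dimension. By Stokes' theorem, $\Wh[f]$ depends neither on $A$ nor on the PL representative $f$. It is additive, because a map which is constant outside a ball admits a primitive $A$ supported in that ball. By Stokes' theorem again, the attaching map of the top cell of $J_p(\Sph)$ has $\Wh=\pm\int_{\Sph^p}\omega^p=\pm p!\ne0$. As $\pi_d(Y)$ is finitely generated of rank one, the claims on the kernel and the image follow. The last identity holds because $mp=N$.
\end{proof}

\subsection{Quantisation of the flux}

For $n\ge0$ let $Q_n:=[-1+2^{-n},1-2^{-n}]^N$. For $n\ge1$ we tile the closure of $Q_n\setminus Q_{n-1}$ by cubes of the grid $2^{-n}\Z^N$. The faces of these cubes form a cell decomposition of $Q$, provided that on each $\partial Q_n$ we use the finer of the two adjacent grids. We triangulate $Q$ by coning off the cells from their centres, in order of increasing dimension, and we order the vertices of a simplex by the dimensions of the corresponding cells.

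The \textbf{level} $n(\tau)$ of a simplex $\tau$ is the least $n\ge1$ with $\tau\subset Q_n$. The faces of $\tau$ have level $n(\tau)$ or $n(\tau)-1$, and $2^{n(\tau)}\tau$ is a translate of one of finitely many simplices. We say that a real cochain $c$ \textbf{has order $s$} if
\[
|c(\tau)|\le C\,2^{-s\,n(\tau)}\qquad\text{for all $\tau$.}
\]
The coboundary preserves the order, and orders add under cup products.

Let $\bar F_\varepsilon$ be the mollifications of $\bar F$. Near any given simplex they are defined, smooth, closed and bounded by $1$ for small $\varepsilon$. By a diagonal argument we fix a sequence $\varepsilon\to0$ along which the limits
\[
\bar c(\tau):=\lim I\bar F_\varepsilon(\tau)\qquad\text{and, in the critical case,}\qquad \bar h(\tau):=\lim h_{\bar F_\varepsilon}(\tau)
\]
exist for all simplices of dimension $m$ and $d$, respectively. Then $\bar c$ is a cocycle of order $m$, and $\bar h$ has order $N$.

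\begin{lemma}\label{lem:quant}
There is an $(m-1)$-cochain $r$ of order $m$ such that the cocycle $c:=\bar c+\delta r$ satisfies
\[
2^{m\,n(\tau)}c(\tau)\in\Z\cap[-C,C]\qquad\text{for all $m$-simplices $\tau$.}
\]
In the critical case, $c^p=\delta h$ for a $d$-cochain $h$ of order $N$.
\end{lemma}

\begin{proof}
Since $Q$ is contractible, $\bar c=\delta a$ for some real cochain $a$. Let $\hat a(\tau)$ be a point of $2^{-m\,n(\tau)}\Z$ closest to $a(\tau)$, and put $r:=\hat a-a$. Then $r$ and $c=\delta\hat a$ have order $m$. The integrality holds because no face of $\tau$ has a higher level than $\tau$.

Now consider the critical case. Applying~\eqref{eq:CS} to $\bar F_\varepsilon$ and passing to the limit, we find
\begin{equation}\label{eq:step1}
\int_\sigma\bar F^p=\bar c^{\,p}(\sigma)+\delta\bar h(\sigma)\qquad\text{for every $N$-simplex $\sigma$.}
\end{equation}
Fix a point $z_0$ with $|z_0|\le1/4$ in the interior of an $N$-simplex. For a $d$-simplex $\tau$ and a.e.\ $z\in Q$, let $\chi_\tau(z)\in\{0,\pm1\}$ be the intersection number of the segment $[z_0,z]$ with $\tau$. We choose the sign so that $\chi_{\partial\sigma}=\one_\sigma-\one_\sigma(z_0)$ for positively oriented $N$-simplices $\sigma$. The simplex $\tau$ lies within $C2^{-n(\tau)}$ of $\partial Q$, and the rays from $z_0$ are uniformly transversal to $\partial Q$. So $\chi_\tau$ is supported in a set of diameter at most $C2^{-n(\tau)}$, and
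\[
g(\tau):=\int_Q\chi_\tau\,\bar F^p
\]
has order $N$. By~\eqref{eq:compat}, $\delta g(\sigma)=\int_\sigma\bar F^p$. Finally, since $m$ is even and $\delta r=c-\bar c$,
\[
c^p-\bar c^{\,p}=\delta\sum_{i=0}^{p-1}\bar c^{\,i}\cup r\cup c^{p-1-i},
\]
and this sum has order $mp=N$. In view of~\eqref{eq:step1}, we obtain $h$ by adding $g-\bar h$ to it.
\end{proof}

\subsection{Construction of the maps}

A \textbf{system} on the $i$-skeleton is a family of PL maps $f_\tau\colon\tau\to Y$, indexed by the simplices of dimension at most $i$, such that
\[
f_\tau|_{\tau'}=D^{n(\tau)-n(\tau')}\circ f_{\tau'}\qquad\text{for every face $\tau'$ of $\tau$.}
\]
Since $D^*\omega=2^m\omega$, a system defines a closed piecewise smooth form on the $i$-skeleton by
\begin{equation}\label{eq:defF}
F|_\tau:=2^{-m\,n(\tau)}f_\tau^*\omega .
\end{equation}
The system has \textbf{finite type} if the maps $f_\tau$, written in barycentric coordinates, belong to a finite list depending only on $d$ and $m$. In that case the factor $2^{-m\,n(\tau)}$ in~\eqref{eq:defF} exactly compensates for the size of $\tau$. So $F$ takes values in a finite set depending only on $d$ and $m$, and in particular $|F|\le C$.

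\begin{proposition}\label{prop:system}
There is a system of finite type on the $N$-skeleton with $IF=c$.
\end{proposition}

\begin{proof}
Fix once and for all a PL extension of every null-homotopic PL map from the boundary of a standard simplex to $Y$. Likewise, for every PL map from a standard $i$-simplex to $Y$ and every class in $\pi_i(Y)$, fix a PL result of inserting this class. With these choices, extension preserves finite type. So does insertion, as long as the inserted classes lie in a finite set depending only on $d$ and $m$.

\emph{Step 1: The $(m+1)$-skeleton.} We map the simplices of dimension at most $m$ to the base point, and insert the class $2^{m\,n(\tau)}c(\tau)\in\Z\cong\pi_m(Y)$ into each $m$-simplex $\tau$. By Lemma~\ref{lem:quant} this system has finite type, and $IF=c$. The induced map on the boundary of an $(m+1)$-simplex $\sigma$ has class $2^{m\,n(\sigma)}\delta c(\sigma)=0$, so the system extends to the $(m+1)$-skeleton. It will not be changed on the $m$-skeleton again.

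\emph{Step 2: Removing the obstructions.} Let $m<i\le d$, and suppose that we have a system of finite type on the $i$-skeleton. For an $(i+1)$-simplex $\sigma$ with facets $\sigma_l$, let $o(\sigma)\in\pi_i(Y)$ be the class of the map on $\partial\sigma$ assembled from the maps $D^{n(\sigma)-n(\sigma_l)}\circ f_{\sigma_l}$. For cochains of any degree with values in $\pi_i(Y)$ we define
\[
\delta_D\kappa(\sigma):=\sum_l(-1)^lD_*^{n(\sigma)-n(\sigma_l)}\kappa(\sigma_l),
\]
so that $\delta_D\delta_D=0$. If
\begin{equation}\label{eq:kill}
\delta_D\kappa=o,
\end{equation}
then, after inserting $-\kappa(\tau)$ into each $i$-simplex $\tau$, the system extends to the $(i+1)$-skeleton.

We solve~\eqref{eq:kill} on $Q_n$ by induction on $n$. The maps $D^{n-n(\tau)}\circ f_\tau$ fit together to a map on the $i$-skeleton of $Q_n$, whose obstruction cocycle is $o_n(\sigma):=D_*^{n-n(\sigma)}o(\sigma)$. For $n=1$ this is a coboundary, since $Q_1$ is contractible. If $\kappa$ has been found on $Q_{n-1}$, then $\kappa_n(\tau):=D_*^{n-n(\tau)}\kappa(\tau)$ satisfies $\delta\kappa_n=o_n$ on $Q_{n-1}$. Since $H^{i+1}(Q_n,Q_{n-1};\pi_i(Y))=0$, it extends to a solution of this equation on $Q_n$. The new simplices all have level $n$, and on them we set $\kappa:=\kappa_n$.

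If $\pi_i(Y)$ is finite, the resulting system has finite type. By Lemma~\ref{lem:target} it only remains to treat $i=d$ in the critical case.

\emph{Step 3: A bounded solution in the critical case.} To a cochain $\kappa$ with values in $\pi_d(Y)$ we associate the real cochain
\[
\tilde\kappa(\tau):=2^{-N\,n(\tau)}\,\Wh(\kappa(\tau)).
\]
As $\Wh\circ D_*=2^N\Wh$, this operation turns $\delta_D$ into $\delta$. For an $N$-simplex $\sigma$ and a primitive $A$ of $F$ on $\partial\sigma$, we get from~\eqref{eq:CS} and Lemma~\ref{lem:quant} that
\[
\tilde o(\sigma)=\int_{\partial\sigma}A\wedge F^{p-1}=c^p(\sigma)+\delta h_F(\sigma)=\delta(h+h_F)(\sigma).
\]
Here $h+h_F$ has order $N$, since $|F|\le C$ on the $d$-skeleton.

Let $\kappa$ be any solution of~\eqref{eq:kill}. Then $h+h_F-\tilde\kappa$ is a real cocycle on $Q$, hence equal to $\delta\gamma$ for some real cochain $\gamma$. The image of $\Wh$ is a non-trivial subgroup of $\R$, so by rounding we find a cochain $\lambda$ with values in $\pi_d(Y)$ such that $\tilde\lambda-\gamma$ has order $N$. Now $\kappa':=\kappa+\delta_D\lambda$ also solves~\eqref{eq:kill}, and
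\[
\tilde\kappa'=h+h_F+\delta(\tilde\lambda-\gamma)
\]
has order $N$. This means that $|\Wh(\kappa'(\tau))|\le C$ for all $\tau$. By Lemma~\ref{lem:target}~(iii), only finitely many classes satisfy this bound. Using $\kappa'$ in place of $\kappa$ completes the proof.
\end{proof}

\subsection{Proof of the extension theorem}

Let $F$ be the form~\eqref{eq:defF} given by Proposition~\ref{prop:system}. It is a closed step form on $Q$ with values in a finite set depending only on $d$ and $m$.

\emph{Step 1: Boundary values.} Let $\eta$ be a smooth $k$-form on $\R^N$. The cycle $Z:=\partial Q_n$ consists of at most $C2^{dn}$ simplices, all of level $n$. With $\Phi:=F-\bar F_\varepsilon$, Stokes' theorem and Lemma~\ref{lem:product} give
\[
\int_{Q_n}d\eta\wedge\Phi=\int_Z\eta\wedge\Phi=(I\eta\cup I\Phi)(Z)+\int_{PZ}d\eta\times\Phi .
\]
The last term is at most $C2^{dn}2^{-Nn}\|d\eta\|_{L^\infty(Q)}$ in modulus. As $\varepsilon\to0$, the other term on the right converges to
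\[
(I\eta\cup\delta r)(Z)=\pm(I\,d\eta\cup r)(Z).
\]
This obeys the same bound, because $r$ has order $m$ and $(k+1)+m=N$. Hence
\[
\Bigl|\int_{Q_n}d\eta\wedge(F-\bar F)\Bigr|\le C2^{-n}\|d\eta\|_{L^\infty(Q)} .
\]Letting $n\to\infty$, we see that $(F-\bar F)\one_Q$ is closed in $\R^N$.

\emph{Step 2: The kernel.} Near almost every point, $F$ is a multiple of the pullback of $\omega$ under an affine map into a simplex of dimension at most $d<N$. So each value $F_0$ of $F$ is annihilated by some vector $v\ne0$. If $dt(v)\ne0$, we may normalise $v$ to $(1,b)$.

Otherwise, choose a rotated cube $Q'$ with no facet parallel to $v$, and put $\varphi:=\frac12\dist(\cdot,\R^N\setminus Q')$ and $\Psi(z):=z-\varphi(z)e_0$. The form
\[
\Psi^*F_0=F_0-d(\varphi\,i_{e_0}F_0)
\]
differs from $F_0$ by a closed form vanishing outside $Q'$, and it takes finitely many values. In $Q'$ it is annihilated by
\[
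(\nabla\Psi)^{-1}v=v+\frac{\partial_v\varphi}{1-\partial_t\varphi}\,e_0 ,
\]
whose time component does not vanish. By Vitali's theorem we can cover $\{F=F_0\}$, up to a null set, by disjoint translated and dilated copies of $Q'$, and make this replacement in each of them. Doing so for each of the finitely many possible $F_0$ proves Theorem~\ref{thm:ext}. \qed

\section{Invariants of the geometric transport equation}\label{sc:gte}

Two closed bounded $m$-forms on $\T^d$ are cohomologous if and only if they have the same mean. In this case $\beta_1-\beta_0=d\alpha$ for some bounded $\alpha$, for instance $\alpha=d^*(-\Delta)^{-1}(\beta_1-\beta_0)$. In the critical case we define the \textbf{relative helicity}
\[
\Hcal(\beta_0,\beta_1;\alpha):=\int_{\T^d}\alpha\wedge\sum_{i=0}^{p-1}\beta_0^i\wedge\beta_1^{p-1-i}.
\]

\begin{theorem}[Reachability]\label{thm:reach}
Let $\beta_0,\beta_1$ be closed bounded $m$-forms on $\T^d$. They are joined by a bounded solution of~\eqref{eq:GTE} if and only if $\beta_1-\beta_0=d\alpha$ for some bounded $\alpha$ which, in the critical case, satisfies $\Hcal(\beta_0,\beta_1;\alpha)=0$. The solution can be chosen with
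\[
\|b\|_\infty\le C,\qquad \|F\|_\infty\le C\bigl(\|\beta_0\|_\infty+\|\beta_1\|_\infty+\|\alpha\|_\infty\bigr).
\]
\end{theorem}

\begin{proof}
Whenever $d\alpha=\beta_1-\beta_0$, the closed form
\[
\bar F:=(1-t)\beta_0+t\beta_1+dt\wedge\alpha
\]
joins $\beta_0$ to $\beta_1$. In the critical case,
\begin{equation}\label{eq:hel}
\int_X\bar F^p=p\int_0^1\!\!\int_{\T^d}\alpha\wedge\bigl((1-t)\beta_0+t\beta_1\bigr)^{p-1}\dd t=\Hcal(\beta_0,\beta_1;\alpha).
\end{equation}
So the condition is sufficient, by Theorem~\ref{thm:ext} applied to $\bar F/\|\bar F\|_\infty$ on $Q=(0,1)^N$ and the remarks in Section~\ref{ss:sol}.

Conversely, let $F=\beta_t+dt\wedge\epsilon_t$ be a bounded solution and put $\alpha:=\int_0^1\epsilon_t\,\dd t$. Then $d\alpha=\beta_1-\beta_0$. Moreover, $F-\bar F=d\gamma$ with $\gamma_t:=\int_0^t\epsilon_s\,\dd s-t\alpha$, which vanishes for $t=0$ and $t=1$. In the critical case, mollification in $x$ and Stokes' theorem give $\int_X\bar F^p=\int_XF^p$. The form $F^p$ has top degree and is annihilated by $(1,b)$, so it vanishes. We conclude by~\eqref{eq:hel}.
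\end{proof}

\begin{remark}\label{rem:hel}
Let $\bar\beta$ be the common mean. Adding a constant form $\xi$ to $\alpha$ changes the relative helicity by $p\int\xi\wedge\bar\beta^{p-1}$. So the helicity condition is void if $\bar\beta^{p-1}\ne0$. If $\bar\beta=0$, then $\beta_i=dA_i$, and integration by parts gives
\[
\Hcal(\beta_0,\beta_1;\alpha)=\int A_1\wedge\beta_1^{p-1}-\int A_0\wedge\beta_0^{p-1}
\]
for every $\alpha$. For lines ($k=1$) and $d\ge3$, the only critical dimension is $d=3$. There the condition is $\Hcal(B_0)=\Hcal(B_1)$ if the mean field vanishes, and it is void otherwise.
\end{remark}

An arbitrary closed bounded form on $X$ corresponds to a solution of the linear equation $\frac{\dd}{\dd t}T_t=\partial R_t$ with bounded densities. This is the equation in the weak differentiability theorem of~\cite{BDR}, and~\eqref{eq:GTE} is the special case $R_t=b_t\wedge T_t$. The next result says precisely how the two are related under weak limits.

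\begin{theorem}[Relaxation]\label{thm:relax}
A closed $m$-form $\bar F\in L^\infty(X)$ is the weak* limit of a sequence of bounded solutions $F_l$ of~\eqref{eq:GTE} if and only if the dimensions are not critical or $\bar F^p=0$ a.e. The $F_l$ can be chosen to be step forms with values in $\|\bar F\|_\infty\Fcal$ and with the same end states as $\bar F$.
\end{theorem}

\begin{proof}
Divide $X$ into cubes of side $1/l$ and apply Theorem~\ref{thm:ext} to $\bar F/\|\bar F\|_\infty$ in each of them. The differences $F_l-\bar F$ are uniformly bounded and have zero mean on each cube, so they converge weakly* to zero.

Necessity is the classical weak continuity of wedge products of closed forms~\cite{Tar}. Indeed, locally $F_l=dA_l$ with $A_l$ converging strongly in $L^1$, and the identity $F_l^i=d(A_l\wedge F_l^{i-1})$ shows inductively that $F_l^i\weaksto\bar F^i$.
\end{proof}

\section{Ideal magnetohydrodynamics}

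In this section $d=3$ and $m=2$. A \textbf{bounded weak solution} of~\eqref{eq:MHD} is a distributional solution with $u,B,q\in L^\infty$. It solves the linear system
\begin{equation}\label{eq:lin}
\partial_tu+\dive S=0,\quad\dive u=0,\qquad\partial_tB+\curl E=0,\quad\dive B=0,
\end{equation}
with the symmetric stress $S$ and the electric field $E$ given by
\begin{equation}\label{eq:exact}
S=u\otimes u-B\otimes B+q\,\mathrm{Id},\qquad E=B\times u .
\end{equation}
For every bounded solution of~\eqref{eq:lin}, the pair $(u,B)$ is weakly* continuous in time and has constant spatial mean.

\subsection{Relaxation and reachability}

\begin{theorem}[Relaxation for MHD]\label{thm:MHDrelax}
Let $(\bar u,\bar S,\bar B,\bar E)\in L^\infty(X)$ solve~\eqref{eq:lin}, with $\bar S$ symmetric. It is the weak* limit of the quadruples $(u_l,S_l,B_l,E_l)$ associated with a sequence of bounded weak solutions of~\eqref{eq:MHD} if and only if $\bar E\cdot\bar B=0$ a.e. These solutions can be chosen with the same end states as $(\bar u,\bar B)$, and with a bound depending only on $\|(\bar u,\bar S,\bar B,\bar E)\|_\infty$.
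\end{theorem}

\begin{theorem}[Reachability for MHD]\label{thm:MHDreach}
Let $u_0,B_0,u_1,B_1\in L^\infty(\T^3;\R^3)$ be divergence-free. There is a bounded weak solution of~\eqref{eq:MHD} on $[0,1]\times\T^3$ with end states $(u_0,B_0)$ and $(u_1,B_1)$ if and only if
\[
\int u_0=\int u_1,\qquad\int B_0=\int B_1,
\]
and, in case $\int B_0=0$, also $\Hcal(B_0)=\Hcal(B_1)$.
\end{theorem}

By the scaling of~\eqref{eq:MHD}, the time interval may have any positive length. Thus a quantity that is conserved by all bounded weak solutions is a function of the means and the helicity, with no assumption on its form or regularity.

\begin{corollary}[Taylor relaxation]\label{cor:taylor}
For all divergence-free $u_0,B_0\in L^\infty(\T^3;\R^3)$ there is a bounded weak solution of~\eqref{eq:MHD} on $[0,\infty)\times\T^3$ with initial datum $(u_0,B_0)$, which for $t\ge1$ minimises $\int|u|^2+|B|^2$ among all states with the same invariants. If $u_0$ and $B_0$ have zero mean, then for $t\ge1$
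\[
u=0,\qquad B=\sqrt{2\pi|\Hcal(B_0)|}\,\bigl(\sin2\pi x_3,\ \pm\cos2\pi x_3,\ 0\bigr),
\]
where the sign is that of $\Hcal(B_0)$.
\end{corollary}

\begin{proof}
If $\int B_0=0$, let $B_*$ be the displayed field. It satisfies $\curl B_*=\pm2\pi B_*$ and $\Hcal(B_*)=\Hcal(B_0)$, and it attains equality in the Fourier inequality $\int|B|^2\ge2\pi|\Hcal(B)|$. Otherwise let $B_*:=\int B_0$. With $u_*:=\int u_0$, the pair $(u_*,B_*(x-(t-1)u_*))$ solves~\eqref{eq:MHD} with $q=0$. Join $(u_0,B_0)$ to its value at $t=1$ by Theorem~\ref{thm:MHDreach}.
\end{proof}

\subsection{A building block}

For $a\in\{0,1\}$ let $\Sym_a$ be the set of symmetric $4\times4$ matrices $U$ with $U_{00}=a$. We collect $(u,S)$ into
\[
U:=\begin{pmatrix}1&u^T\\u&S\end{pmatrix}\in\Sym_1 ,
\]
so that~\eqref{eq:lin} reads $dF=0$, $\dive_{t,x}U=0$. We call a value $(F,U)$ \textbf{exact} if~\eqref{eq:exact} holds for some $q\in\R$. A bounded pair $(F,U)$ is \textbf{regular} if, on an open set of full measure, $F$ is locally constant and $U$ is continuous.

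A \textbf{perturbation in} a bounded open set $\Omega\subset\R^4$ is a bounded pair $(G,W)$, with $W\in\Sym_0$, which vanishes outside $\Omega$ and satisfies $dG=0$ and $\dive_{t,x}W=0$ in $\R^4$. Uniformly bounded a.e.\ limits of perturbations are perturbations. In particular, uniformly bounded regular perturbations in disjoint open sets add up to a regular perturbation.

The following lemma opens thin lenses in which the electromagnetic field vanishes identically, and deposits stress in them.

\begin{lemma}\label{lem:lens}
Let $F_0$ be a $2$-covector, $\nu\notin\R\,dt$ a covector, and $\Sigma\in\Sym_0$, with $\nu\wedge F_0=0$ and $\Sigma\nu=0$. Let $0<\theta\le1/2$ and $\eta>0$. In every bounded open set $\Omega$ there is a regular perturbation $(G,W)$ such that $F_0+G$ is simple and, at almost every point of $\Omega$, either
\[
\bigl|F_0+G-(1-\theta)^{-1}F_0\bigr|+|W-\Sigma|\le\eta,
\]
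or
\[
F_0+G=0\quad\text{and}\quad\bigl|W+\tfrac{1-\theta}{\theta}\Sigma\bigr|\le\eta .
\]
If $F_0=0$, then $G=0$.
\end{lemma}

\begin{proof}
Write $F_0=\nu\wedge\mu$, with $\mu=0$ if $F_0=0$. Choose linear coordinates $(s,y)\in\R\times\R^3$ with $ds=\nu$. Let $\Psi\in C^{1,1}(\R)$ be the even function supported in $[-1,1]$ with
\[
\Psi''=-\tfrac{1-\theta}{\theta}\ \text{ on }\{|s|<\theta\},\qquad\Psi''=1\ \text{ on }\{\theta<|s|<1\}.
\]
For small $\varrho>0$ put $h(y):=\varrho(1-|y|^2)$. On the lens $\Lambda:=\{|s|<h(y)\}$ define
\[
\varphi:=\tfrac{\theta}{1-\theta}\,h\,\Psi'(s/h),\qquad\phi:=h^2\,\Psi(s/h),
\]
and extend both functions by zero. Then $\varphi\in W^{1,\infty}(\R^4)$ and $\phi\in W^{2,\infty}(\R^4)$. Uniformly in $\Lambda$,
\[
d\varphi=\tfrac{\theta}{1-\theta}\Psi''(s/h)\,\nu+O(\varrho),\qquad\nabla^2\phi=\Psi''(s/h)\,\nu\otimes\nu+O(\varrho).
\]
On $\{|s|<\theta h\}$ we have exactly $\varphi=-s$. On the open set $\{\theta h<|s|<h\}$ the function $\varphi$ is smooth, and we replace it by its affine interpolant on a fine, locally finite triangulation with simplices of bounded eccentricity. This keeps the boundary values and changes $d\varphi$ by at most $\varrho$.

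Since $\nu\notin\R\,dt$, there is a vector $a$ with $\nu(a)=1$ and $dt(a)=0$. Set
\[
G:=d\varphi\wedge\mu,\qquad W:=(\partial_a^2\phi)\,\Sigma+(\Sigma:\nabla^2\phi)\,a\otimes a-a\otimes\Sigma\nabla\partial_a\phi-\Sigma\nabla\partial_a\phi\otimes a .
\]
Direct differentiation gives $\dive_{t,x}W=0$, and $W\in\Sym_0$ because $a_0=0$ and $\Sigma_{00}=0$. As $\Sigma\nu=0$, we have $W=\Psi''(s/h)\Sigma+O(\varrho)$. Also, $F_0+G=d(s+\varphi)\wedge\mu$. For small $\varrho$ this proves the lemma for $\Omega=\Lambda$. In general we cover $\Omega$, up to a null set, by disjoint translated and dilated copies of $\Lambda$.
\end{proof}

\subsection{From step forms to exact solutions}

The next proposition is close to the result of~\cite{FLS2} on piecewise constant fields. We need a version which is local and allows an arbitrary velocity and stress.

\begin{proposition}\label{prop:exact}
Let $\Fcal'$ be a finite set of $2$-covectors, each annihilated by a vector $(1,b)$. Let $(F,U)$ be a regular pair on a cube $Q$, with $F\in\Fcal'$, $U\in\Sym_1$ and $|U|\le M$. Then there is a perturbation $(G,W)$ in $Q$, bounded in terms of $\Fcal'$ and $M$, such that $(F+G,U+W)$ is exact a.e.\ in $Q$.
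\end{proposition}

\begin{proof}
Let $\Mcal$ be the set of simple $2$-covectors with $B\ne0$. It contains $\Fcal'\setminus\{0\}$. For $F\in\Mcal$ put
\[
v:=\frac{E\times B}{|B|^2},\qquad\Ucal(F):=(1,v)\otimes(1,v)-(0,B)\otimes(0,B).
\]
Then $(F,\Ucal(F))$ is exact, and $\Ucal$ is Lipschitz on compact subsets of $\Mcal$. Let $\lambda_j:=\prod_{i=1}^j(1-2^{-i})^{-3}$, a sequence which increases to a finite limit $\lambda_\infty$. Fix a compact neighbourhood $\Kcal$ in $\Mcal$ of the set $[1,\lambda_\infty]\cdot(\Fcal'\setminus\{0\})$. In this proof $C$ depends on $\Fcal'$ and $M$.

\emph{Step 1: Three laminations.} Let $F_0\in\Kcal$, $R\in\Sym_0$, $0<\theta\le1/2$ and $\eta>0$. We claim that in every bounded open set there is a regular perturbation $(G,W)$ with $|W|\le C|R|/\theta+\eta$ such that, almost everywhere, either $F_0+G=0$ or
\begin{equation}\label{eq:three}
F_0+G\in\Mcal\quad\text{and}\quad\bigl|F_0+G-(1-\theta)^{-3}F_0\bigr|+|W-R|\le\eta .
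\end{equation}

The plane $V(F_0):=\{\nu:\nu\wedge F_0=0\}$ does not contain $dt$, because $B\ne0$. Take an orthonormal basis $\nu_1,\nu_2$ of it, put $\nu_0:=dt$, and complete these three covectors to a basis by a unit covector orthogonal to them. The dual basis $a_0,\dots,a_3$ is bounded uniformly on $\Kcal$. Write $R=\sum R^{ij}a_i\otimes a_j$, where $R^{00}=0$, and put
\[
\Sigma_3:=R^{12}(a_1+a_2)\otimes(a_1+a_2),\qquad\nu_3:=\nu_1-\nu_2 .
\]
No term of $R-\Sigma_3$ contains both $a_1$ and $a_2$. Let $\Sigma_2$ be the sum of those terms which contain $a_1$, and let $\Sigma_1$ be the sum of the others. Then
\[
R=\Sigma_1+\Sigma_2+\Sigma_3,\qquad\Sigma_i\in\Sym_0,\qquad\Sigma_i\nu_i=0,\qquad|\Sigma_i|\le C|R| .
\]

Apply Lemma~\ref{lem:lens} with $(\nu_1,\Sigma_1)$. On each open piece where the new form is a non-zero constant $F'$, it is as close to $(1-\theta)^{-1}F_0$ as we wish. So $V(F')$ contains a covector $\nu_2'$ close to $\nu_2$. A linear change of variables which is close to the identity and fixes $dt$ then gives $\Sigma_2'\in\Sym_0$ close to $\Sigma_2$ with $\Sigma_2'\nu_2'=0$. Apply the lemma with $(\nu_2',\Sigma_2')$ on this piece, and repeat once more with $(\nu_3,\Sigma_3)$. Regions where the form has become zero are left untouched. This proves the claim.

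\emph{Step 2: The magnetised region.} Starting from $(F_0,U_0):=(F,U)$, we construct regular pairs $(F_j,U_j)$ such that, on $\Omega_j:=\{F_j\ne0\}$,
\begin{equation}\label{eq:iter}
F_j\in\Kcal,\qquad|U_j-\Ucal(F_j)|\le C_02^{-j}.
\end{equation}
For $j=0$ this holds with a suitable $C_0=C_0(\Fcal',M)\ge1$. For $j\ge1$, cover $\Omega_{j-1}$, up to a null set, by disjoint open balls on which $F_{j-1}$ is constant and $U_{j-1}$ oscillates by at most $\eta_j$. In a ball with centre $z$, apply Step 1 with $\eta:=\eta_j$ and
\[
\theta:=2^{-j},\qquad R:=\Ucal\bigl((1-\theta)^{-3}F_{j-1}(z)\bigr)-U_{j-1}(z).
\]
By~\eqref{eq:iter}, $|R|\le C2^{-j}$. By~\eqref{eq:three}, on $\Omega_j$ we have
\[
|F_j-\lambda_jF|\le\lambda_\infty(\eta_1+\dots+\eta_j),\qquad|U_j-\Ucal(F_j)|\le C\eta_j .
\]
So~\eqref{eq:iter} persists if the $\eta_j$ are small enough.

The sets $\Omega_j$ decrease. On $\Omega_{j-1}\setminus\Omega_j$ we have $|U_j|\le|U_{j-1}|+C\le C$, and the pair is never changed there again. On $\Omega_\infty:=\bigcap_j\Omega_j$ we have $|F_j-F_{j-1}|\le C2^{-j}$. Hence $(F_j,U_j)$ converges boundedly a.e., and the limit is exact on $\Omega_\infty$. Up to a null set, $Q\setminus\Omega_\infty$ is an open set $O$ on which the limit form vanishes and the limit matrix is continuous and bounded by $C$.

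\emph{Step 3: The field-free region.} On $O$ it remains to solve the Euler equations, as in~\cite{DS}. For $U\in\Sym_1$, let $\mathsf d(U)$ be the difference between the largest and the smallest eigenvalue of $S-u\otimes u$. The value $(0,U)$ is exact if and only if $\mathsf d(U)=0$. We can write
\[
S-u\otimes u=q\,\mathrm{Id}+w_1\otimes w_1+w_2\otimes w_2,\qquad|w_i|^2\le\mathsf d(U).
\]
The matrix $\Sigma:=(1,u)\otimes(0,w_1)+(0,w_1)\otimes(1,u)$ belongs to $\Sym_0$. It annihilates every covector $\nu\ne0$ which vanishes on $(1,u)$ and $(0,w_1)$, and such a $\nu$ is not a multiple of $dt$. Replacing $U$ by $U\pm\Sigma$ replaces $u$ by $u\pm w_1$ and deletes the term $w_1\otimes w_1$ in the last display.

We apply Lemma~\ref{lem:lens}, with $F_0=0$ and $\theta=1/2$, on small balls where $U$ is nearly constant, and then treat $w_2$ in the same way. If $\mathsf d\le\bar{\mathsf d}\le C$ on $O$ to begin with, this gives a regular perturbation after which $\mathsf d$ is as small as we wish a.e.\ in $O$. It changes $u$ by at most $3\bar{\mathsf d}^{1/2}$, and $U$ by at most $C(1+\|u\|_\infty)\bar{\mathsf d}^{1/2}$. We iterate, achieving $\mathsf d\le4^{-j}$ at the $j$th step. The velocities stay bounded by $C$, so the matrices converge in $L^\infty(O)$, and the limit has $\mathsf d=0$.
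\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:MHDrelax}]
Necessity follows from Theorem~\ref{thm:relax}. For sufficiency, that theorem provides step forms $F_l\weaksto\bar F$ with the end states of $\bar F$ and with values in $\|\bar F\|_\infty\Fcal$.

Next we regularise $\bar U$. Let $u_0,u_1$ be the end states of $\bar u$, and let $\varepsilon\in(0,1/4)$. Extend $(\bar u,\bar S)$ by $(u_0,0)$ for $t<0$ and by $(u_1,0)$ for $t>1$. Mollify in time at scale $\varepsilon$ and apply $e^{\varepsilon^2\Delta}$ in space. Then reparametrise $[-\varepsilon,1+\varepsilon]$ affinely to $[\varepsilon,1-\varepsilon]$, multiplying the stress by the corresponding factor. On $(0,\varepsilon)$ use
\[
u(t):=e^{t^2\Delta}u_0,\qquad S:=-2t\,(\nabla u+\nabla u^T),
\]
which solves $\partial_tu+\dive S=0$ and satisfies $|S|\le C\|u_0\|_\infty$. On $(1-\varepsilon,1)$ use the time reversal of the same construction for $u_1$. Letting $\varepsilon\to0$, we obtain divergence-free fields $U_l\to\bar U$ in $L^1$ with $\|U_l\|_\infty\le C\|\bar U\|_\infty$. They have the end states $u_0,u_1$ and are continuous off two time slices.

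Finally, apply Proposition~\ref{prop:exact} to $(F_l,U_l)$ in each cube of the grid of side $1/l$. The result solves~\eqref{eq:lin} and~\eqref{eq:exact} and has the same end states. The perturbations are uniformly bounded and have zero mean on each cube, so they converge weakly* to zero. The bound depends only on $\|\bar F\|_\infty$ and $\|\bar U\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MHDreach}]
The conditions are necessary by~\eqref{eq:lin}, Theorem~\ref{thm:reach} and Remark~\ref{rem:hel}. If they hold, the same theorem gives a bounded pair $(\bar B,\bar E)$ with $\bar E\cdot\bar B=0$ which joins $B_0$ to $B_1$. Let $w$ be the solution of $\Delta w=u_1-u_0$ with zero mean. It is divergence-free and Lipschitz. Then
\[
\bar u:=(1-t)u_0+tu_1,\qquad\bar S:=-(\nabla w+\nabla w^T)
\]
complete $(\bar B,\bar E)$ to a bounded solution of~\eqref{eq:lin}, and Theorem~\ref{thm:MHDrelax} applies.
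\end{proof}

\section{Rigidity for continuous driving fields}

The driving fields constructed above are discontinuous. We now show that this cannot be avoided when the magnetic field has a positive component, as in the presence of a guide field. For $H\in C^\infty(\T^3)$ consider
\[
\beta_H:=dx_1\wedge dx_2+dH\wedge dx_3,\qquad\text{that is,}\qquad B=(\partial_2H,-\partial_1H,1).
\]
These fields all have the same non-zero mean, so any two of them are joined by a bounded solution of~\eqref{eq:GTE}, and even of~\eqref{eq:MHD}.

The return map $\phi_H$ of the field lines to $\{x_3=0\}$ is the Hamiltonian diffeomorphism of $\T^2$ generated by $H$, with $x_3$ as time. Hofer's distance $\rho$ on the group of such maps is invariant under conjugation by area-preserving diffeomorphisms, and satisfies $\rho(\phi_H,\phi_{H'})\le2\|H-H'\|_\infty$. By the theorem of Hofer, Polterovich and Lalonde--McDuff, it is non-degenerate; see~\cite{LM,Pol}. The following argument rests on the relation between $\rho$ and the curvature of Hamiltonian connections~\cite{Pol}.

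\begin{theorem}[Rigidity]\label{thm:rigid}
Suppose that $\beta_{H_0}$ and $\beta_{H_1}$ are joined by a bounded solution of~\eqref{eq:GTE} such that $b_t$ is continuous for a.e.\ $t$ and the third component of the magnetic field satisfies $B^3\ge c>0$ a.e. Then $\phi_{H_0}$ is a $\rho$-limit of conjugates of $\phi_{H_1}$. In particular,
\[
\rho(\phi_{H_0},\mathrm{id})=\rho(\phi_{H_1},\mathrm{id}),
\]
and if $H_0=0$, then every field line of $\beta_{H_1}$ closes after one turn.
\end{theorem}

\begin{proof}
Denote mollification in $x$ at scale $\varepsilon$ by a subscript. Since $E=B\times b$, the quantity $\|E_\varepsilon-B_\varepsilon\times b\|_{L^\infty(\T^3)}$ at time $t$ is bounded by $\|B\|_\infty$ times the oscillation of $b_t$ at scale $\varepsilon$. By dominated convergence,
\[
\eta_\varepsilon:=\int_0^1\|E_\varepsilon\cdot B_\varepsilon\|_{L^\infty(\T^3)}\,\dd t\to0 .
\]
As $B^3_\varepsilon\ge c$, we may write
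\[
E_\varepsilon=B_\varepsilon\times w+g\,e_3,\qquad w:=\frac{E_\varepsilon\times e_3}{B^3_\varepsilon},\qquad g:=\frac{E_\varepsilon\cdot B_\varepsilon}{B^3_\varepsilon}.
\]
For fixed $\varepsilon$, all spatial derivatives of $w$ and $g$ are bounded uniformly in $t$. The flow $\Psi_t$ of $w$ thus consists of smooth diffeomorphisms, and it preserves $x_3$. From $\partial_t\beta_\varepsilon+d(i_w\beta_\varepsilon)=-dg\wedge dx_3$ we obtain $\partial_t(\Psi_t^*\beta_\varepsilon)=-d(g\circ\Psi_t)\wedge dx_3$. Integrating,
\[
\Psi_1^*\beta_{(H_1)_\varepsilon}=\beta_{(H_0)_\varepsilon-G},\qquad G:=\int_0^1g\circ\Psi_t\,\dd t,\qquad\|G\|_\infty\le\eta_\varepsilon/c .
\]
Hence the restriction $\psi$ of $\Psi_1$ to $\{x_3=0\}$ preserves area, and $\psi^{-1}\phi_{(H_1)_\varepsilon}\psi=\phi_{(H_0)_\varepsilon-G}$. Since $(H_i)_\varepsilon\to H_i$ uniformly, $\rho(\psi^{-1}\phi_{H_1}\psi,\phi_{H_0})\to0$.
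\end{proof}

For $H=s\sin2\pi x_1$, the number $\rho(\phi_H,\mathrm{id})$ is continuous in $s$ and vanishes only for $s=0$. So there is a continuum of mutually unreachable states in this class. Our last example shows that this is due to the continuity of $b$, and not to the lower bound on $B^3$ alone.

\begin{example}\label{ex:reconnect}
We join $\beta_H$ with $H=0$ to a field whose return map is not the identity, by a bounded solution with $B^3\equiv1$. We work in a small disc of $\T^2$ around the origin and write $x=(x',x_3)$. Any closed bounded simple form with $B^3\equiv1$ is a bounded solution, with $b=E\times e_3$.

Let $\zeta(r,\vartheta):=(r/\sqrt2,2\vartheta)$ in polar coordinates. This map is Lipschitz, two-to-one, and pulls back the area form to itself. Choose a smooth family $\Gamma_{t,x_3}$ of area-preserving diffeomorphisms of the plane, supported close to the origin and equal to the identity if $t=0$ or $x_3\notin(0,\frac12)$. We require that $x_3\mapsto\Gamma_{1,x_3}$ carries a small disc $\mathsf D$ once around the origin by translations, without touching the origin. Such a family is obtained by cutting off the stream functions of translations. Put $f(t,x):=\Gamma_{t,x_3}^{-1}(\zeta(x'))$. Then $f^*(dy_1\wedge dy_2)$ is a bounded solution with $B^3\equiv1$ which starts from the uniform field.

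At $t=1$, the two vertical tubes over $\zeta^{-1}(\mathsf D)$ have reconnected into one solid torus. It has smooth coordinates $(y,s)\in\mathsf D\times\R/2\Z$, where $y=f$ and $s=x_3$ modulo $1$, and there the field is $dy_1\wedge dy_2$. Let $g^t$ be the flow of a non-zero Hamiltonian $K\in C_c^\infty(\mathsf D)$, so small that $g^1\ne\mathrm{id}$. Let $\chi$ be a smooth function on $\R/2\Z$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\frac32]$. During a second time interval, we deform the field in the solid torus by the smooth isotopy $(y,s)\mapsto(g^{t\chi(s)}y,s)$. The resulting field differs from the previous one only where $x_3\in[\frac12,1]$.

During a third time interval, we run the first stage backwards in $\{0\le x_3\le\frac12\}$ and leave the rest unchanged. We arrive at a smooth field $\beta_H$, with $H=\pm\chi'(s)K(y)$ on the two tubes and $H=0$ elsewhere. Its return map is conjugate to $g^1$ on one tube and to $g^{-1}$ on the other.
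\end{example}

\begin{thebibliography}{99}

\bibitem{AK} V.~I. Arnold and B.~A. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{BBV} R.~Beekie, T.~Buckmaster and V.~Vicol, \emph{Weak solutions of ideal MHD which do not conserve magnetic helicity}, Ann. PDE 6 (2020).

\bibitem{Ber} A.~Berdnikov, \emph{Lipschitz null-homotopy of mappings $S^3\to S^2$}, preprint, 2018.

\bibitem{BM} A.~Berdnikov and F.~Manin, \emph{Scalable spaces}, Invent. Math. 229 (2022).

\bibitem{BD} P.~Bonicatto and G.~Del Nin, \emph{Well-posedness of the transport of normal currents by time-dependent vector fields}, preprint, 2025.

\bibitem{BDR} P.~Bonicatto, G.~Del Nin and F.~Rindler, \emph{Transport of currents and geometric Rademacher-type theorems}, arXiv:2207.03922.

\bibitem{BDR2} P.~Bonicatto, G.~Del Nin and F.~Rindler, \emph{Existence and uniqueness for the transport of currents by Lipschitz vector fields}, J. Funct. Anal. 286 (2024).

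\bibitem{CKS} R.~E. Caflisch, I.~Klapper and G.~Steele, \emph{Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD}, Comm. Math. Phys. 184 (1997).

\bibitem{CDMW} G.~R. Chambers, D.~Dotterrer, F.~Manin and S.~Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. 31 (2018).

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).

\bibitem{DFLM} G.~Del Nin, D.~Faraco, S.~Lindberg and F.~Mengual, \emph{Turbulent dynamos on bounded domains and their generalization to the geometric transport equation}, arXiv:2605.20451.

\bibitem{Dup} J.~L. Dupont, \emph{Curvature and Characteristic Classes}, Lecture Notes in Math. 640, Springer, 1978.

\bibitem{EPT} A.~Enciso, D.~Peralta-Salas and F.~Torres de Lizaur, \emph{Helicity is the only integral invariant of volume-preserving transformations}, Proc. Natl. Acad. Sci. USA 113 (2016).

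\bibitem{FL} D.~Faraco and S.~Lindberg, \emph{Proof of Taylor's conjecture on magnetic helicity conservation}, Comm. Math. Phys. 373 (2020).

\bibitem{FLS1} D.~Faraco, S.~Lindberg and L.~Sz\'ekelyhidi Jr., \emph{Bounded solutions of ideal MHD with compact support in space-time}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{FLS2} D.~Faraco, S.~Lindberg and L.~Sz\'ekelyhidi Jr., \emph{Magnetic helicity, weak solutions and relaxation of ideal MHD}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Fre} M.~H. Freedman, \emph{A note on topology and magnetic energy in incompressible perfectly conducting fluids}, J. Fluid Mech. 194 (1988).

\bibitem{FH} M.~H. Freedman and Z.-X. He, \emph{Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. 134 (1991).

\bibitem{GM} P.~Griffiths and J.~Morgan, \emph{Rational Homotopy Theory and Differential Forms}, 2nd ed., Birkh\"auser, 2013.

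\bibitem{Hat} A.~Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.

\bibitem{KL} E.~Kang and J.~Lee, \emph{Remarks on the magnetic helicity and energy conservation for ideal magneto-hydrodynamics}, Nonlinearity 20 (2007).

\bibitem{LM} F.~Lalonde and D.~McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995).

\bibitem{Man} F.~Manin, \emph{Plato's cave and differential forms}, Geom. Topol. 23 (2019).

\bibitem{MS} S.~M\"uller and V.~\v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003).

\bibitem{Pol} L.~Polterovich, \emph{The Geometry of the Group of Symplectic Diffeomorphisms}, Birkh\"auser, 2001.

\bibitem{Tar} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear Analysis and Mechanics, Heriot-Watt Symposium IV, Pitman, 1979.

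\bibitem{Tay} J.~B. Taylor, \emph{Relaxation of toroidal plasma and generation of reverse magnetic fields}, Phys. Rev. Lett. 33 (1974).

\bibitem{WY} S.~Wenger and R.~Young, \emph{Lipschitz extensions into jet space Carnot groups}, Math. Res. Lett. 17 (2010).

\bibitem{Whi} J.~H.~C. Whitehead, \emph{An expression of Hopf's invariant as an integral}, Proc. Natl. Acad. Sci. USA 33 (1947).

\bibitem{Wol} L.~Woltjer, \emph{A theorem on force-free magnetic fields}, Proc. Natl. Acad. Sci. USA 44 (1958).

\bibitem{Zee} E.~C. Zeeman, \emph{Relative simplicial approximation}, Proc. Cambridge Philos. Soc. 60 (1964).

\end{thebibliography}

\end{document}
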